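\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rW}{\mathrm{W}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\ux}{{\underline x}}
\newcommand{\uz}{{\underline z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
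\newcommand{\Pf}{\noindent{\bf Proof:}\ }
\newcommand{\Pfof}[1]{\noindent{\bf Proof of #1:}\ }
\newcommand{\cqfd}{\hfill$\square$\medskip}

\begin{document}

\title{Bounds, regularity and screening for electronic reduced density matrices, uniformly in the size of the molecule.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ground states of the Coulomb Hamiltonian with arbitrarily many electrons and fixed nuclei, assuming only a bound on the nuclear charge per unit ball. We prove that the $k$-particle reduced density matrices are bounded by $C^k$, Lipschitz, and real analytic away from collisions. Away from the nuclei, the one-particle matrix is $\rC^{4,\alpha}$ across the diagonal. In a neutral molecule, all moments of the smeared electrostatic potential are bounded at every point. No constant depends on the number of electrons or nuclei. Consequently the ground states of growing pieces of a crystal, or of disordered matter, converge along subsequences to locally neutral infinite-volume states with the same regularity.
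\end{abstract}

\section{Introduction.}

For a given molecule, much is known about the regularity of the reduced density matrices of an electronic bound state. The state is Lipschitz \cite{k}. The reduced densities and density matrices are real analytic away from collisions \cite{fhhs,hs1,j1,j2}. Away from the nuclei, the one-particle matrix has bounded fifth derivatives near the diagonal \cite{hs2,he}. Its $j$-th eigenvalue is $O(j^{-8/3})$, and this order is attained \cite{so1,so2,fs}. Jecko and No\^us \cite{jn} found the exact regularity of the $(N-1)$-particle matrix at external collisions and identified its fifth order cusp. Their paper is our starting point.

These results give no control that is uniform in the size of the molecule. The proofs use elliptic estimates in dimension $3N$ and treat attraction and repulsion separately. Inside a cluster of $L$ atoms, each of the two potentials is of order $L^{2/3}$. But density matrices are used precisely because they should stay meaningful for large molecules and solids, where the wave function does not.

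What is known uniformly in the size comes from the stability of matter \cite{dl,lt} and from the thermodynamic limit of the energy \cite{ll,f,hls}. It concerns averages over the whole system. For the number of electrons in one prescribed unit ball, such energy estimates give a positive power of $N$ (see also \cite{a} on local upper bounds). To our knowledge, even a uniform bound on this number was not available for general ground states. Uniform local bounds are known in the Thomas--Fermi--von Weizs\"acker model \cite{cll,no} and for the classical Coulomb gas \cite{as,t}. We refer to \cite{le1,le2} for open problems on infinite Coulomb systems.

Here we prove such bounds for the full Schr\"odinger Hamiltonian, and we make the regularity theory independent of the size.

Let $W(x)=|x|^{-1}$ on $\R^3$. The nuclear charge is a finite positive measure $\nu$ of mass $Z>0$, and $V=W*\nu$. A molecule corresponds to $\nu=\sum_{l=1}^LZ_l\delta_{R_l}$, and a jellium background is also allowed. Let $\cH_N$ be the antisymmetric subspace of $\rL^2(\R^3;\C^q)^{\otimes N}$, where $q$ is the number of spin states. On $\cH_N$ we consider
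\begin{equation}\label{eq:H}
H_N\ =\ \sum_{j=1}^N\bigl(-\Delta_{x_j}-V(x_j)\bigr)+\sum_{i<j}W(x_i-x_j),\qquad E_N=\inf\operatorname{spec}H_N .
\end{equation}
Let $\psi\in\cH_N$ be normalised, with $H_N\psi=E\psi$. Our only assumption is that, for some $\kappa>0$,
\begin{equation}\label{eq:hyp}
\sup_{x\in\R^3}\nu\bigl(B(x;1)\bigr)\leq\kappa\qquad\text{and}\qquad E\leq E_N+\kappa .
\end{equation}
Every ground state satisfies the second condition. {\em Throughout, $C$ denotes constants that depend only on $\kappa$, on $q$, and on the parameters shown as subscripts.}

For $1\leq k\leq N$ and $\ux,\ux'\in\R^{3k}$, we set
\begin{equation}\label{eq:gamma}
\gamma_k(\ux;\ux')=\frac{N!}{(N-k)!}\int_{\R^{3(N-k)}}\psi(\ux;y)\,\overline{\psi(\ux';y)}\,dy,\qquad\rho_k(\ux)=\operatorname{tr}\gamma_k(\ux;\ux).
\end{equation}
The last $N-k$ spins are summed over, so $\gamma_k(\ux;\ux')$ is a $q^k\times q^k$ matrix. We write $|\gamma_k|$ for its Hilbert--Schmidt norm. Note the normalisation: $\int\rho_1=N$. For $k>N$, we put $\gamma_k=0$. Let $\Gamma$ be the operator with kernel $\gamma_1$. We call finitely many points of $\R^3$ {\em $\delta$-separated} if they are at distance at least $\delta$ from each other and from $\supp\nu$.

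\begin{theorem}\label{th:reg}
Assume \eqref{eq:hyp}. Let $k\geq1$ and $0<\delta\leq1$.
\begin{enumerate}
\item Everywhere, $\rho_k\leq C^k$ and $|\gamma_k|\leq C^k$. Both functions are Lipschitz, with constant at most $C_k$.
\item For all multiindices $\beta$,
\[
|\partial^\beta\rho_k(\ux)|\leq C_{k,\delta}^{1+|\beta|}\,\beta!\qquad\text{and}\qquad|\partial^\beta\gamma_k(\ux;\ux')|\leq C_{k,\delta}^{1+|\beta|}\,\beta!\,,
\]
provided that the $k$ points of $\ux$, respectively the $2k$ points of $(\ux;\ux')$, are $\delta$-separated.
\item Let $0<\alpha<1$. If $a$ and $a'$, possibly equal, are at distance at least $\delta$ from $\supp\nu$, then the $\rC^{4,\alpha}$ norm of $\gamma_1$ on $B(a;\delta/2)\times B(a';\delta/2)$ is at most $C_{\alpha,\delta}$.
\item If $\Lambda$ is a union of $M$ disjoint unit cubes, the $j$-th largest eigenvalue of $1_\Lambda\Gamma1_\Lambda$ is at most $C\,(M/j)^{8/3}$.
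\end{enumerate}
\end{theorem}

Upper bounds do not exclude that some part of a large molecule is left without electrons. The second theorem does. We write $\E$ for the expectation when $(x_1;\cdots;x_N)$ has the law $|\psi|^2$. We fix once and for all a radial probability density $\eta\in\rC_c^\infty(B(0;1))$ and define the smeared electrostatic potential of all charges,
\begin{equation}\label{eq:Phi}
\Phi(z)\ =\ (V*\eta)(z)-\sum_{j=1}^N(W*\eta)(z-x_j).
\end{equation}

\begin{theorem}\label{th:screen}
Assume \eqref{eq:hyp} and $N\geq Z$.
\begin{enumerate}
\item For all $p\geq1$ and $z\in\R^3$, we have $\E|\Phi(z)|^p\leq C_p$.
\item For all $p\geq1$ and $f\in\rC_c^2(\R^3)$,
\begin{equation}\label{eq:stat}
\Bigl(\E\,\Bigl|\sum_j(f*\eta)(x_j)-\int f*\eta\,d\nu\Bigr|^p\Bigr)^{1/p}\ \leq\ C_p\,\|\Delta f\|_{\rL^1}.
\end{equation}
Every ball $B$ of radius $R\geq1$ satisfies $|\int_B\rho_1-\nu(B)|\leq CR^2$.
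\item If $\psi$ is a ground state, then $E_{N-1}-E_N\leq C$. If moreover $\nu$ is supported in a ball of radius $R\geq1$, then $N\leq Z+CR$.
\end{enumerate}
\end{theorem}

Together, the theorems yield a thermodynamic limit for the states themselves, with no average over translations.

\begin{corollary}\label{cor:limit}
Let $\nu_\infty=\sum_lZ_l\delta_{R_l}$ be an infinite, locally finite configuration of nuclei with charge at most $\kappa$ in each unit ball. Let $\nu_n$ be its restriction to a bounded set containing $B(0;n)$. Let $\psi_n$ be a ground state for $\nu_n$ with $\lceil\nu_n(\R^3)\rceil$ electrons, which exists by {\rm\cite{z}}. Along a subsequence, all the matrices $\gamma_k$ converge locally uniformly. The limits are the reduced density matrices of a locally normal state on the algebra of canonical anticommutation relations. They satisfy the conclusions of Theorem~\ref{th:reg}, and $|\int_B\rho_1-\nu_\infty(B)|\leq CR^2$ for every ball $B$ of radius $R\geq1$.
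\end{corollary}

\begin{remark}\rm We add some comments.
\begin{enumerate}
\item The estimate $\rho_k\leq C^k$ is the Ruelle bound of statistical mechanics \cite{r}. It needs neither neutrality, nor a spectral gap, nor any smallness.
\item In Theorem~\ref{th:reg}, $\rC^{4,\alpha}$ cannot be replaced by $\rC^5$, by the result of \cite{jn} for the ground state of helium. The exponent $8/3$ is optimal by \cite{so2}. We do not obtain a uniform version of the pointwise bound on fifth derivatives in \cite{he}. We reach the order five in the integrated form \eqref{eq:tail}.
\item For a test function on scale $R$, the right side of \eqref{eq:stat} is of order $R$. Independent electrons would give $R^{3/2}$.
\item For a roughly spherical piece of crystal with $L$ nuclei, Theorem~\ref{th:screen} bounds the excess charge by $CL^{1/3}$, the order of the capacity. Lieb's general bound \cite{li} is $N<2Z+L$.
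\item The constants depend on $\kappa$, so nothing is claimed about very heavy nuclei. We do not treat positive temperatures, and we prove neither uniqueness nor an intrinsic characterisation of the limit states.
\end{enumerate}
\end{remark}

The main new tool is Lemma~\ref{lm:ins}. We add an electron at a prescribed point $y$, in a radial orbital whose radius follows the distance from $y$ to the nearest electron. This creates no exchange term and leaves the position law of the other electrons unchanged. Averaging over $y$ then removes the long range part of the Coulomb potential, by Newton's theorem. This is a quantum counterpart of Lieb's separation argument for classical minimisers (see \cite{le1}) and of Thoma's isotropic averaging \cite{t}. Trial states built on nearest neighbour distances go back to Dyson \cite{d}.

The second idea is to control distant charges by Harnack's inequality: their contribution to the energy is harmonic in a parameter, and the variational principle bounds it from below. We also use the Schr\"odinger inequality of \cite{ho}, the exponential factor of \cite{hhs}, and Hunziker's twist \cite{hu}, which was applied to densities in \cite{j1,j2}.

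Section~\ref{s:not} collects notation and standard facts. In Section~\ref{s:ins} we prove the screened operator inequalities. Section~\ref{s:bounds} contains the pointwise bounds, Section~\ref{s:anal} the analyticity, and Section~\ref{s:diag} the study of the diagonal. Theorem~\ref{th:screen} and Corollary~\ref{cor:limit} are proved in Section~\ref{s:screen}. Two elementary lemmas are left to the Appendix.

\section{Notation and well-known facts.}\label{s:not}

We write $B(x;r)$ for open balls, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $t_+=\max(t;0)$. The quadratic and sesquilinear forms of an operator $A$ are $A[\xi]$ and $A[\xi,\xi']$. Operator inequalities are meant in the sense of forms. We set $\cQ_n=\cH_n\cap\rW^{1,2}$, $\cH_0=\C$, and $H_0=0$.

For a finite positive measure $\sigma$, let
\[
H_n(\sigma)=H_n+\sum_{j=1}^n(W*\sigma)(x_j),\qquad E_n(\sigma)=\inf\operatorname{spec}H_n(\sigma)\quad\text{on }\cH_n .
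\]
By Hardy's inequality, this operator is self-adjoint on $\cH_n\cap\rW^{2,2}$, with form domain $\cQ_n$. We use the same symbol for its form on functions with less symmetry. Sending one electron to infinity shows that $E_n\leq E_{n-1}$.

Let $\rho_\xi$ and $t_\xi$ be the sums of the one-particle marginals of $|\xi|^2$ and $|\nabla_{x_j}\xi|^2$, that is, the density and the kinetic energy density of $\xi\in\cQ_n$. Then $|\nabla\sqrt{\rho_\xi}|^2\leq t_\xi$ (see \cite{ho}). The local Hardy inequality reads
\begin{equation}\label{eq:hardy}
\int_{B(y;1)}|x-y|^{-2}\,|f(x)|^2\,dx\ \leq\ C\,\|f\|^2_{\rW^{1,2}(B(y;1))}.
\end{equation}
For a real, bounded, Lipschitz function $F$ on $\R^{3n}$, we have the IMS formula
\[
H_n(\sigma)[F\phi]=\re H_n(\sigma)[F^2\phi,\phi]+\||\nabla F|\phi\|^2 .
\]
In particular, whatever the symmetry of $F$,
\begin{equation}\label{eq:ims}
(H_N-E)[F\psi]\ =\ \bigl\||\nabla F|\,\psi\bigr\|^2 .
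\end{equation}
Newton's theorem states that $(W*\mu)(x)=\int\max(|x|;|y|)^{-1}d\mu(y)$ for a radial measure $\mu$. Thus $W*\mu\leq W$ if $\mu$ is a radial probability measure.

We shall work with the probability density $\chi$ and the screened potentials $Y$ and $U$ given by
\[
\chi(x)=\frac{e^{-|x|}}{8\pi},\qquad Y=W-W*\chi=e^{-|x|}\Bigl(\frac1{|x|}+\frac12\Bigr),\qquad U=Y*\nu=V-V*\chi .
\]
Note that $4\pi\chi\leq Y$ and $W*\chi\leq1/2$. Summing over unit cubes, we get from \eqref{eq:hyp} that
\begin{equation}\label{eq:sum}
\chi*\nu\ \leq\ C .
\end{equation}
For $h\in\R^3$, let $\rd_hf=f(\cdot+h)-f$ and $\rD_h=\rd_h+\rd_{-h}$. We call $g:\R^3\to\,]0;\infty[$ a {\em weight} if $g$ is integrable and $\log g$ is Lipschitz with constant $1$. Weights are bounded. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lm:U}
We have $\|Uf\|\leq C\|f\|_{\rW^{1,2}}$, $U\leq-\Delta/2+C$, and $\|U\|_{\rL^2(B(y;1))}\leq C$ for all $y$. For $|h|\leq1$,
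\[
\|\rd_hY\|_{\rL^{6/5}(B(y;1))}\leq C|h|\,e^{-|y|},\qquad\|\rD_hY\|_{\rL^{6/5}(B(y;1))}\leq C|h|^{3/2}e^{-|y|}.
\]
The last two bounds hold for $U$ without the factor $e^{-|y|}$.
\end{lemma}

\begin{lemma}\label{lm:count}
For every $\varepsilon>0$, every weight $g$, and every finite family $(y_j)$ in $\R^3$,
\[
\sum_jg(y_j)\ \leq\ \varepsilon\sum_{i\neq j}g(y_i)\,Y(y_i-y_j)+C_\varepsilon\int g .
\]
\end{lemma}

Finally, we need the Gaussian bound for Schr\"odinger semigroups \cite[Section B.6]{si}. The kernel of $e^{\Delta+U}$ on $\rL^2(\R^3)$ satisfies
\begin{equation}\label{eq:heat}
0\ \leq\ e^{\Delta+U}(x;y)\ \leq\ C\,e^{-|x-y|^2/8},
\end{equation}
with a constant that depends only on $\sup_y\|U\|_{\rL^2(B(y;1))}$.

\section{Insertion of an electron and screened inequalities.}\label{s:ins}

In this section, $n\geq1$ and the finite positive measure $\sigma$ are arbitrary. The constants do not depend on them.

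\begin{lemma}\label{lm:ins}
Let $V_1=\min(W;1)*\nu$. For $y\in\R^3$, let $\ell_y=\min(1;|y-x_1|;\cdots;|y-x_{n-1}|)$. There is a universal $c_0$ such that, on $\cQ_{n-1}$,
\begin{equation}\label{eq:ins}
E_n(\sigma)\ \leq\ H_{n-1}(\sigma)+\sum_{j=1}^{n-1}W(y-x_j)+(W*\sigma)(y)-V_1(y)+c_0\,\ell_y^{-2}.
\end{equation}
\end{lemma}

\Pf Choose a real $\varphi\in\rC_c^\infty(]1;2[)$ with $\int\varphi(t)^2\,dt/t=1$, and a normalised radial $f\in\rC_c^\infty(B(0;1);\C^q)$. For $\xi\in\cQ_{n-1}$ and $0<r<1$, set
\[
\xi_r=\varphi(\ell_y/r)\,\xi\in\cQ_{n-1},\qquad f_r=r^{-3/2}f\bigl((\cdot-y)/r\bigr).
\]
Since $0<\ell_y\leq1$ almost everywhere, $\int_0^1\varphi(\ell_y/r)^2\,dr/r=1$. Since $|\nabla\ell_y|\leq1$ on $\R^{3(n-1)}$, the IMS formula gives
\begin{equation}\label{eq:ims-r}
\int_0^1H_{n-1}(\sigma)[\xi_r]\,\frac{dr}r\ \leq\ H_{n-1}(\sigma)[\xi]+\Bigl(\int t\,\varphi'(t)^2\,dt\Bigr)\|\ell_y^{-1}\xi\|^2 .
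\end{equation}
The last norm is finite by Hardy's inequality.

Let $\phi_r\in\cQ_n$ be $n^{-1/2}$ times the alternating sum of the $n$ functions obtained from $f_r\otimes\xi_r$ by putting $f_r$ in the $j$-th place. On the support of $\xi_r$, no electron lies in $B(y;r)$. So, on the support of the $j$-th function, $x_j$ is the only electron in that ball. The $n$ supports are therefore disjoint. As $H_n(\sigma)$ is local and symmetric, the variational principle for $\phi_r$ reads
\[
E_n(\sigma)\,\|\xi_r\|^2\ \leq\ H_n(\sigma)[f_r\otimes\xi_r].
\]
By Newton's theorem, $\min(W(x-y);1)\leq(W*|f_r|^2)(x)\leq W(x-y)$. Hence the right side is at most
\[
\Bigl(H_{n-1}(\sigma)+\sum_jW(y-x_j)+(W*\sigma)(y)-V_1(y)+r^{-2}\|\nabla f\|^2\Bigr)[\xi_r].
\]
On the support of $\xi_r$ we have $r^{-2}\leq4\ell_y^{-2}$. We integrate against $dr/r$ and use \eqref{eq:ims-r}. \cqfd

Let $\mu_x=\frac12(\delta_x+\chi(\cdot-x))$, so that $W*\mu_0=W-Y/2$. For $\ux\in\R^{3k}$, let $\mu_\ux=\sum_{i\leq k}\mu_{x_i}$.

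\begin{proposition}\label{prop:screened}
Let $1\leq k\leq n$. For all $\ux\in\R^{3k}$,
\begin{align}
E_n(\sigma)\ \leq\ &E_{n-k}(\sigma+\mu_\ux)+\sum_{i\leq k}\bigl(W*\chi*\sigma-V*\chi\bigr)(x_i)\nonumber\\
&+\sum_{i<j\leq k}(W*\chi*\mu_0)(x_i-x_j)+Ck .\label{eq:iter}
\end{align}
For almost all $\ux$, we have, as forms on $\cQ_{n-k}$ in the variables $x_{k+1},\dots,x_n$,
\begin{equation}\label{eq:screened}
H_n(\sigma)+\Delta_\ux-E_n(\sigma)\ \geq\ \frac12\sum_{i\leq k}\,\sum_{i<j\leq n}Y(x_i-x_j)-\sum_{i\leq k}\bigl(U(x_i)+C\bigr).
\end{equation}
Here $H_n(\sigma)+\Delta_\ux$ is the Hamiltonian with the first $k$ electrons frozen at $\ux$.
\end{proposition}

\Pf We integrate \eqref{eq:ins} against $\chi(y-x)\,dy$. For $0<\varepsilon\leq1$,
\begin{align*}
\int\chi(y-x)\,\ell_y^{-2}\,dy\ &\leq\ \varepsilon^{-2}+\sum_j\int_{B(x_j;\varepsilon)}\frac{\chi(y-x)}{|y-x_j|^2}\,dy\\
&\leq\ \varepsilon^{-2}+3\varepsilon\sum_jY(x-x_j).
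\end{align*}
We fix $\varepsilon$ with $3c_0\varepsilon\leq1/2$. The terms containing $x_j$ then add up to at most $(W*\chi+Y/2)(x-x_j)=(W*\mu_x)(x_j)$. Moreover $(V-V_1)*\chi\leq C$ by \eqref{eq:sum}, because $(W-1)_+*\chi\leq C\chi$. This proves \eqref{eq:iter} for $k=1$. The general case follows by induction, since $\sigma$ is arbitrary.

Next, we have the identity
\begin{align*}
H_n(\sigma)+\Delta_\ux\ =\ &H_{n-k}(\sigma+\mu_\ux)+\frac12\sum_{i\leq k<j}Y(x_i-x_j)\\
&+\sum_{i<j\leq k}W(x_i-x_j)+\sum_{i\leq k}(W*\sigma-V)(x_i).
\end{align*}
We bound the first term from below by \eqref{eq:iter}. Since $W*\chi*\sigma\leq W*\sigma$ and $W*\chi*\mu_0\leq W-Y/2$, we obtain \eqref{eq:screened}. \cqfd

The right side of \eqref{eq:screened} contains only short range potentials. A first consequence is that the energy above the ground state controls the local kinetic energy of any state.

\begin{proposition}\label{prop:coercive}
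For every weight $g\leq1/2$ and every $\phi\in\cQ_n$,
\begin{equation}\label{eq:coercive}
\int g\,(t_\phi+\rho_\phi)\ \leq\ C\Bigl(H_n(\sigma)-E_n(\sigma)+\int g\Bigr)[\phi].
\end{equation}
In particular, for all $y\in\R^3$,
\begin{equation}\label{eq:coercive-ball}
\|\sqrt{\rho_\phi}\|^2_{\rW^{1,2}(B(y;1))}\ \leq\ \int_{B(y;1)}(t_\phi+\rho_\phi)\ \leq\ C\bigl(H_n(\sigma)-E_n(\sigma)+1\bigr)[\phi].
\end{equation}
\end{proposition}

\Pf For $S\subset\{1;\cdots;n\}$, let $F_S=\prod_{i\in S}g(x_i)^{1/2}\prod_{i\notin S}(1-g(x_i))^{1/2}$. Then
\[
\sum_SF_S^2=1,\qquad\sum_{S\ni i}F_S^2=g(x_i),\qquad\sum_S|\nabla F_S|^2\leq\frac12\sum_ig(x_i).
\]
The function $F_S\phi$ is antisymmetric in the variables outside $S$. So \eqref{eq:screened} and Lemma~\ref{lm:U} give
\[
\bigl(H_n(\sigma)-E_n(\sigma)\bigr)[F_S\phi]\ \geq\ \sum_{i\in S}\Bigl(-\frac12\Delta_{x_i}+\frac14\sum_{j\neq i}Y(x_i-x_j)-C\Bigr)[F_S\phi].
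\]
For $i\in S$, we have $|\nabla_{x_i}(F_S\phi)|^2\geq F_S^2(|\nabla_{x_i}\phi|^2/2-|\phi|^2/4)$. Summing over $S$ with the IMS formula, we get
\[
\bigl(H_n(\sigma)-E_n(\sigma)\bigr)[\phi]\ \geq\ \frac14\int g\,t_\phi+\frac14\Bigl(\sum_{i\neq j}g(x_i)Y(x_i-x_j)\Bigr)[\phi]-C\int g\,\rho_\phi .
\]
Lemma~\ref{lm:count} with a small $\varepsilon$ yields \eqref{eq:coercive}. For \eqref{eq:coercive-ball}, take $g=e^{-|\cdot-y|}/2$. \cqfd

\section{Pointwise bounds on the density matrices.}\label{s:bounds}

For $1\leq k\leq N$, we introduce the vector valued function
\[
u_k(\ux)\ =\ \bigl(N!/(N-k)!\bigr)^{1/2}\,\psi(\ux;\cdot)\ \in\ \cK_k:=\C^{q^k}\otimes\cH_{N-k}.
\]
We write $|\cdot|$ for the norm of $\cK_k$ and keep $\|\cdot\|$ for the $\rL^2$ norm in all variables. Then $\rho_k=|u_k|^2$, and $\gamma_k(\ux;\ux')$ is a sesquilinear expression in $u_k(\ux)$ and $u_k(\ux')$, bounded by $|u_k(\ux)|\,|u_k(\ux')|$. Part 1 of Theorem~\ref{th:reg} thus follows from Propositions~\ref{prop:ruelle} and~\ref{prop:lip} below.

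\begin{proposition}\label{prop:ruelle}
We have $\rho_k\leq C^k$ almost everywhere, and $\int_{B(\uz;1)}|\nabla u_k|^2\leq C_k$ for all $\uz\in\R^{3k}$.
\end{proposition}

\Pf Let $g$ be a weight, $F=\prod_{i\leq k}g(x_i)^{1/2}$, $m_k=\int F^2\rho_k$, and $m_0=1$. We have $|\nabla F|^2\leq kF^2/4$. By \eqref{eq:ims}, \eqref{eq:screened}, Lemma~\ref{lm:U}, and \eqref{eq:hyp},
\begin{equation}\label{eq:weighted}
\|\nabla_\ux(Fu_k)\|^2+\sum_{i\leq k<j}Y(x_i-x_j)[Fu_k]\ \leq\ Ck\,m_k .
\end{equation}
By symmetry, each $i$ contributes equally to the sum. Hence $\sum_{j>k}Y(x_k-x_j)[Fu_k]\leq Cm_k$.

Apply Lemma~\ref{lm:count} to the points $x_k,\dots,x_N$. Multiply by $\frac{N!}{(N-k+1)!}|\psi|^2\prod_{i<k}g(x_i)$ and integrate. The result is $m_k\leq\varepsilon Cm_k+C_\varepsilon m_{k-1}\int g$. With $\varepsilon$ small, this gives $m_k\leq(C\int g)^k$.

Now choose the weight $g=\sum_{i\leq k}e^{-|\cdot-z_i|}$, of integral $8\pi k$. In the expansion of $\prod_ig(x_i)$, we keep the $k!$ terms in which each $z_i$ occurs once. Since $\rho_k$ is symmetric,
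\begin{equation}\label{eq:avg}
\int\prod_{i\leq k}e^{-|x_i-z_i|}\,\rho_k(\ux)\,d\ux\ \leq\ \frac{(Ck)^k}{k!}\ \leq\ C^k .
\end{equation}
With the same $g$, \eqref{eq:weighted} gives the bound on $\nabla u_k$.

It remains to pass from \eqref{eq:avg} to a pointwise bound. Let $s=|u_k|\in\rW^{1,2}(\R^{3k})$, $s_\varepsilon=(s^2+\varepsilon)^{1/2}$, and $0\leq\varphi\in\rC_c^\infty(\R^{3k})$. We test the eigenvalue equation against $\varphi u_k/s_\varepsilon$. Since $|\nabla s_\varepsilon|\leq|\nabla u_k|$, we have
\[
\re\langle\nabla(\varphi u_k/s_\varepsilon),\nabla u_k\rangle\ \geq\ \nabla\varphi\cdot\nabla s_\varepsilon .
\]
Using \eqref{eq:screened} and letting $\varepsilon\to0$, we get $K[\varphi,s]\leq0$, where $K=\sum_{i\leq k}(-\Delta_{x_i}-U(x_i)-C)$. This extends to all nonnegative $\varphi\in\rW^{1,2}$. As $e^{-tK}$ preserves positivity, $t\mapsto\langle e^{-tK}\varphi,s\rangle$ is nondecreasing. So $s\leq e^{-K}s$.

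The kernel of $e^{-K}$ is a product. By \eqref{eq:heat}, it is at most $C^k\prod_ie^{-|x_i-z_i|}$. The Cauchy--Schwarz inequality and \eqref{eq:avg} give $s(\uz)^2\leq C^k$. \cqfd

To differentiate the equation, we have to control the force exerted by distant charges. Define on $\cK_k$
\begin{equation}\label{eq:B}
\sB(\ux)\ =\ H_{N-k}+\sum_{i\leq k<j}W(x_i-x_j)-\sum_{i\leq k}(V*\chi)(x_i)-E+c_k .
\end{equation}
By \eqref{eq:iter} with $\sigma=0$, and since $W*\chi*\mu_0\leq1/2$, we can choose $c_k$, depending only on $k$ and $\kappa$, so that for all $\ux$
\begin{equation}\label{eq:B-lower}
\sB(\ux)\ \geq\ H_{N-k}(\mu_\ux)-E_{N-k}(\mu_\ux)+1\ \geq\ 1 .
\end{equation}
The eigenvalue equation becomes
\begin{equation}\label{eq:u}
(-\Delta_\ux+\sB+P)\,u_k=0,\qquad P(\ux)=\sum_{i<j\leq k}W(x_i-x_j)-\sum_{i\leq k}U(x_i)-c_k .
\end{equation}

\begin{lemma}\label{lm:harnack}
For all $\xi\in\C^{q^k}\otimes\cQ_{N-k}$ and $\ux\in\R^{3k}$,
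\begin{align}
\sup_y\|\sqrt{\rho_\xi}\|^2_{\rW^{1,2}(B(y;1))}\ &\leq\ C\,\sB(\ux)[\xi],\label{eq:B-dens}\\
\bigl|\nabla_\ux\,\sB(\ux)[\xi]\bigr|\ &\leq\ C_k\,\sB(\ux)[\xi].\label{eq:B-grad}
\end{align}
In particular, $\sB(\ux)\leq e^{C_k|\ux-\ux'|}\sB(\ux')$. If $k=1$ and $\sB_0(x)=\sB(x)-\sum_{j\geq2}Y(x-x_j)$, then $|\nabla_x^2\sB_0(x)[\xi]|\leq C\,\sB(x)[\xi]$.
\end{lemma}

\Pf The bound \eqref{eq:B-dens} follows from \eqref{eq:B-lower} and \eqref{eq:coercive-ball}.

Fix $\ux$ and $i\leq k$, and let $m=\sB(\ux)[\xi]\geq|\xi|^2$. Let $b(y)\geq0$ be the value of the same form when $x_i$ is replaced by $y$. Then
\[
b=Y*\rho_\xi+b_0,\qquad-\Delta b_0=4\pi\,\chi*\bigl(\rho_\xi-|\xi|^2\nu\bigr).
\]
The function $Y*\rho_\xi$ is $\rC^1$, by Hardy's inequality and the continuity of translations in $\rW^{1,2}$. By \eqref{eq:B-dens}, \eqref{eq:hardy} and \eqref{eq:sum}, the functions $Y*\rho_\xi$ and $\Delta b_0$ and their gradients are bounded by $Cm$ on all of $\R^3$. Thus $b_0\geq-Cm$ everywhere, and $b_0(x_i)\leq m$.

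Subtract from $b_0$ the Coulomb potential of a smooth cut-off of $-\Delta b_0/(4\pi)$. This potential has $\rC^2$ norm at most $Cm$, and the difference is harmonic on $B(x_i;1)$. There, the difference is at least $-Cm$, and it is at most $Cm$ at the centre. By Harnack's inequality and the interior estimates for harmonic functions, its first and second derivatives at $x_i$ are bounded by $Cm$. So are those of $b_0$, and the claims follow. \cqfd

A Hermitian form that is bounded by $C\sB$ on the diagonal is bounded by $C\sB[\xi]^{1/2}\sB[\xi']^{1/2}$ at $(\xi;\xi')$. We shall apply this to the derivatives in Lemma~\ref{lm:harnack}.

\begin{proposition}\label{prop:lip}
We have $|\nabla u_k|\leq C_k$ almost everywhere. For all $\uz\in\R^{3k}$,
\begin{equation}\label{eq:second}
\int_{B(\uz;1)}\bigl(|\nabla^2u_k|^2+\sB[\nabla u_k]+\sB[u_k]\bigr)\,d\ux\ \leq\ C_k .
\end{equation}
\end{proposition}

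\Pf All derivatives are taken in $\ux$. Let $\lambda(x)$ be $|x|/2$ times a fixed smooth cut-off function equal to $1$ near $0$. Then $|\Delta\lambda-Y|\leq C\chi$ and $|\nabla^2\lambda|\leq CY$. Set
\[
J(\ux)=\frac12\sum_{i<j\leq k}\lambda(x_i-x_j)-\sum_{i\leq k}(\lambda*\nu)(x_i).
\]
The functions $J$, $\nabla J$ and $\Delta J-P$ are bounded by $C_k$, and so is the $\rL^2$ norm of $\nabla^2J$ on each unit ball. By Hardy's inequality, $w=e^{-J}u_k$ lies in $\rW^{2,2}(\R^{3N})$. By \eqref{eq:u},
\[
(-\Delta+\sB)w=f:=2\nabla J\cdot\nabla w+(|\nabla J|^2+\Delta J-P)w,\qquad|f|\leq C_k(|\nabla w|+|w|).
\]
We test this equation against $\varphi w$ and $-\dv(\varphi\nabla w)$, with a real $\varphi\in\rC_c^\infty(\R^{3k})$. The integrations by parts are valid for smooth $w$, and extend to $\rW^{2,2}(\R^{3N})$ by Hardy's inequality. We find, in the sense of distributions on $\R^{3k}$,
\begin{align*}
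-\tfrac12\Delta|w|^2+|\nabla w|^2+\sB[w]\ &=\ \re\langle w,f\rangle,\\
-\tfrac12\Delta|\nabla w|^2+|\nabla^2w|^2+\sB[\nabla w]\ &=\ \dv\re\langle\nabla w,f\rangle-\re\langle\Delta w,f\rangle\\
&\qquad-\re\sum_a(\partial_a\sB)[\partial_aw,w].
\end{align*}
By \eqref{eq:B-grad}, the last sum is bounded by $\sB[\nabla w]/2+C_k\sB[w]$. Let $s=|\nabla w|^2+A|w|^2$, with a large constant $A$ depending only on $k$ and $\kappa$. Then
\begin{equation}\label{eq:bernstein}
-\Delta s+|\nabla^2w|^2+\sB[\nabla w]+\sB[w]\ \leq\ C_ks+\dv G,\qquad|G|\leq C_ks .
\end{equation}
Let $\mathcal G\geq0$ be the kernel of $(1-\Delta)^{-1}$ on $\R^{3k}$, and $\mathsf g=\mathcal G+|\nabla\mathcal G|$. Since $s$ is integrable, \eqref{eq:bernstein} implies $s\leq C_k\,\mathsf g*s$. The function $e^{|\ux|/2}\mathsf g$ is in $\rL^1\cap\rL^r$ for some $r>1$. By Young's inequality, some convolution power of $\mathsf g$ is bounded by $C_ke^{-|\ux|/2}$. Hence $s\leq C_k\,e^{-|\cdot|/2}*s\leq C_k$, by Proposition~\ref{prop:ruelle}.

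Integrating \eqref{eq:bernstein} against a cut-off function now gives \eqref{eq:second} for $w$. Both bounds pass to $u_k=e^Jw$. \cqfd

\section{Analyticity away from collisions.}\label{s:anal}

Let $a_1,\dots,a_m$ be $\delta$-separated and $0<r\leq\delta/4$. Fix a real $\zeta\in\rC_c^\infty(B(0;1))$ equal to $1$ on $B(0;1/2)$. For $\theta=(\theta_1;\cdots;\theta_m)\in\R^{3m}$, set
\[
T_\theta(x)\ =\ x+\sum_l\zeta\bigl((x-a_l)/r\bigr)\,\theta_l .
\]
If $|\theta|$ is small compared with $r$, then $T_\theta-\mathrm{id}$ is Lipschitz with constant $1/2$. So $T_\theta$ is a diffeomorphism, and it preserves each ball $B(a_l;r)$. The operator
\[
(\cU_\theta\phi)(x_1;\cdots;x_N)\ =\ \prod_j\bigl(\det T_\theta'(x_j)\bigr)^{1/2}\,\phi(T_\theta x_1;\cdots;T_\theta x_N)
\]
is unitary on $\cH_N$ and preserves $\cQ_N$. It commutes with the number $\cN$ of electrons in $\bigcup_lB(a_l;r)$.

\begin{proposition}\label{prop:twist}
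There are $r,r'>0$, depending only on $m$, $\delta$ and $\kappa$, such that $\psi_\theta=\cU_\theta\psi$ extends holomorphically to $\{\theta\in\C^{3m};|\theta|<r'\}$. On this ball, $\|\cN^{k/2}\psi_\theta\|\leq C_{k,m,\delta}$ for all $k\geq0$.
\end{proposition}

\Pf Let $Q=H_N-E_N+1$ and $\epsilon=E-E_N+1\leq1+\kappa$. Let $\Pi$ be the indicator function of $\{\cN\geq1\}$. By \eqref{eq:hardy} and \eqref{eq:coercive-ball}, $\Pi\leq\cN\leq Cmr^2Q$. We fix $r$ so that $\epsilon\Pi\leq Q/4$. In the rest of the proof, constants may depend on $m$ and $\delta$.

For real $\theta$, write $Q[\cU_\theta^{-1}\phi]=Q[\phi]+\mathsf k_\theta[\phi]+\mathsf v_\theta[\phi]$, where $\mathsf k_\theta$ and $\mathsf v_\theta$ are the changes in kinetic and potential energy. Explicitly,
\[
\mathsf k_\theta[\phi]=\sum_j\Bigl(\bigl\|{}^tT_\theta'(x_j)^{-1}\bigl(\nabla_{x_j}-\tfrac12\nabla\log\det T_\theta'(x_j)\bigr)\phi\bigr\|^2-\|\nabla_{x_j}\phi\|^2\Bigr).
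\]
The coefficients of the $j$-th term vanish at $\theta=0$, and they vanish when $x_j$ is outside the balls. They extend holomorphically to small complex $\theta$. By \eqref{eq:coercive-ball}, the extension satisfies $|\mathsf k_\theta[\phi]|\leq C|\theta|\,Q[\phi]$.

We claim that $\theta\mapsto\mathsf v_\theta[\phi]$ is harmonic on a ball of $\R^{3m}$ whose radius depends only on $r$. Indeed, $T_\theta x_i-T_\theta x_j=x_i-x_j+\sum_lc_l\theta_l$ with real scalars $c_l$, and this vector has length at least $|x_i-x_j|/2$. So $W(T_\theta x_i-T_\theta x_j)$ is harmonic in $\theta$ and at most $2W(x_i-x_j)$. Likewise $V(T_\theta x_j)$ is harmonic in $\theta$, because the balls avoid $\supp\nu$. Integration against $|\phi|^2$ proves the claim.

Since $Q\geq0$, we have $\mathsf v_\theta[\phi]\geq-Q[\phi]-\mathsf k_\theta[\phi]\geq-CQ[\phi]$. Moreover $\mathsf v_0=0$. Apply Poisson's formula to the nonnegative harmonic function $\mathsf v_\theta[\phi]+CQ[\phi]$. It shows that $\mathsf v_\theta[\phi]$ extends holomorphically to a smaller complex ball, where it is bounded by $CQ[\phi]$. By the Schwarz lemma, it is bounded by $C|\theta|\,Q[\phi]$.

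By polarisation, $R(\theta)=Q^{-1/2}(\mathsf k_\theta+\mathsf v_\theta)Q^{-1/2}$ is a holomorphic family of bounded operators. It satisfies $\|R(\theta)\|\leq1/4$ for $|\theta|<4r'$, with $r'$ as in the statement.

For real $\theta$, we have $(Q+\mathsf k_\theta+\mathsf v_\theta)\psi_\theta=\epsilon\psi_\theta$ and $(1-\Pi)\psi_\theta=(1-\Pi)\psi$. Therefore
\[
\psi_\theta\ =\ \epsilon\,Q^{-1/2}\bigl(1+R(\theta)-\epsilon\,Q^{-1/2}\Pi Q^{-1/2}\bigr)^{-1}Q^{-1/2}(1-\Pi)\psi .
\]
The right side is holomorphic for $|\theta|<4r'$, with norm at most $2\epsilon$.

Let $\Pi_n$ be the indicator function of $\{\cN=n\}$. For real $\theta$, Proposition~\ref{prop:ruelle} gives
\[
\|\Pi_n\psi_\theta\|^2=\|\Pi_n\psi\|^2\leq\E\tbinom{\cN}{n}\leq C^n/n!\,.
\]
For $\theta=\theta'+i\theta''$ with $|\theta|<r'$, consider the subharmonic function $\log\|\Pi_n\psi_{\theta'+\lambda\theta''}\|$ on the half disc $\{|\lambda|<2,\ \operatorname{Im}\lambda>0\}$. The two constants theorem at $\lambda=i$ gives $\|\Pi_n\psi_\theta\|\leq C(C^n/n!)^{c}$, with a universal $c>0$. This bounds all moments of $\cN$. \cqfd

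\Pfof{Theorem~\ref{th:reg}, part 2} Let $O=\bigcup_lB(a_l;r/2)$. On $B(a_l;r/2)$, the map $T_\theta$ is the translation by $\theta_l$. For real $\theta$ and $\ux,\ux'\in O^k$, a change of variables gives
\[
\gamma_k(T_\theta\ux;T_\theta\ux')\ =\ \frac{N!}{(N-k)!}\int\psi_\theta(\ux;y)\,\overline{\psi_{\bar\theta}(\ux';y)}\,dy,
\]
where $T_\theta$ acts on each point. The right side is holomorphic in $\theta$ with values in $\rL^2(O^k\times O^k)$. Its norm is at most $\|\cN^{k/2}\psi_\theta\|\,\|\cN^{k/2}\psi_{\bar\theta}\|$. The corresponding expression for $\rho_k$ obeys the same bound in $\rL^1(O^k)$.

Take for $a_l$ the given $2k$ points, respectively $k$ points. Cauchy's inequalities bound the distributional derivatives of order $\beta$ by $C_{k,\delta}^{1+|\beta|}\beta!$, in $\rL^2$, respectively $\rL^1$, of $\prod_lB(a_l;r/2)$. Sobolev's embedding makes the bounds pointwise. \cqfd

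The same argument with $k=m=1$ gives the following. If $a$ is at distance at least $\delta$ from $\supp\nu$, then
\begin{equation}\label{eq:along}
\bigl\|(\partial_x+\partial_{x'})^\beta\gamma_1\bigr\|_{\rL^2(B(a;r/2)^2)}\ \leq\ C_{\beta,\delta}\qquad\text{for all }\beta .
\end{equation}

\section{Fourier transform of localisations of the one-particle matrix.}\label{s:diag}

From now on, $k=1$, $u=u_1$, and $\sB(x)$ is given by \eqref{eq:B}.

\begin{proposition}\label{prop:tail}
Let $z\in\R^3$, let $\zeta\in\rC_c^\infty(B(z;2))$ be real, and let $w=\zeta u$. Then
\begin{equation}\label{eq:tail}
\int_{|p|\geq K}|\hat w(p)|^2\,dp\ \leq\ CK^{-5}\qquad\text{for all }K\geq1,
\end{equation}
where $C$ depends also on the $\rC^3$ norm of $\zeta$. The same bound holds for the Fourier series of $w$ on the cube $z+[-\pi;\pi]^3$.
\end{proposition}

\Pf By \eqref{eq:u}, we have $(-\Delta+\sB)w=Uw+f$, with $f=c_1w-2\nabla\zeta\cdot\nabla u-(\Delta\zeta)u$. By \eqref{eq:second}, $f$ is bounded in $\rW^{1,2}(\R^3;\cK_1)$. For $|h|\leq1$, let
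\[
\varphi=\rD_hw,\qquad I^2=\int\bigl(|\nabla\varphi|^2+\sB[\varphi]\bigr)\,dx<\infty .
\]
The function $\varphi$ is supported in $B(z;3)$. On $B(z;4)$, all the forms $\sB(x)$ are comparable. We test the equation against $\rD_h\varphi$ and use the product rule $\rD_h(ab)=a\,\rD_hb+(\rD_ha)b+\sum_\pm(\rd_{\pm h}a)(\rd_{\pm h}b)$. This gives
\[
I^2=\int\Bigl(\langle\varphi,\rD_hf\rangle+\langle\varphi,\rD_h(Uw)\rangle-\sum_\pm(\rd_{\pm h}\sB)[\varphi,\rd_{\pm h}w]-(\rD_h\sB)[\varphi,w]\Bigr)dx .
\]
We show that each of the four terms is at most $C|h|^{3/2}I$.

Since $\rD_h=-\rd_h\rd_{-h}$, the first is at most $|h|^2\|\nabla\varphi\|\,\|\nabla f\|$.

In the second, we use the product rule again. We have $\|U\varphi\|\,\|\rD_hw\|\leq C|h|^2I$. For the other pieces, we combine $\|\varphi\|_{\rL^6(\R^3;\cK_1)}\leq CI$ with the $\rL^{6/5}$ bounds of Lemma~\ref{lm:U} and with $|w|\leq C$, $|\rd_{\pm h}w|\leq C|h|$.

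By Lemma~\ref{lm:harnack} and \eqref{eq:second}, the third term is at most $C|h|^2I$. The same holds for the contribution of $\sB_0$ to the fourth.

The remaining contribution is that of the electronic collisions. The density of the vector $w(x)$ is $\zeta(x)^2\rho_2(x;\cdot)\leq C$. By the Cauchy--Schwarz inequality, Lemma~\ref{lm:U}, Sobolev's embedding, and \eqref{eq:B-dens},
\begin{align*}
\Bigl|\Bigl\langle\varphi(x),\sum_{j\geq2}(\rD_hY)(x-x_j)\,w(x)\Bigr\rangle\Bigr|\ &\leq\ C\int|\rD_hY(x-y)|\,\rho_{\varphi(x)}(y)^{1/2}\,dy\\
&\leq\ C|h|^{3/2}\,\sB(x)[\varphi(x)]^{1/2}.
\end{align*}
Its integral over $B(z;3)$ is at most $C|h|^{3/2}I$.

Hence $I\leq C|h|^{3/2}$, and so $\int|p|^2\sin^4(p\cdot h/2)\,|\hat w(p)|^2\,dp\leq C|h|^3$. Take for $Kh$ each of the three coordinate vectors. This bounds the integral of $|\hat w|^2$ over $K\leq|p|\leq2K$ by $CK^{-5}$, and a dyadic sum gives \eqref{eq:tail}. Since $\varphi$ is supported inside the cube, the argument applies to the Fourier series too. \cqfd

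\Pfof{Theorem~\ref{th:reg}, parts 3 and 4} In view of part 2, it is enough to prove part 3 near the diagonal. Take $a$ and $r$ as in \eqref{eq:along}, and $\zeta\in\rC_c^\infty(B(a;r/2))$ equal to $1$ on $B(a;r/4)$. Set
\[
F(p;p')=\iint e^{-ip\cdot x+ip'\cdot x'}\,\zeta(x)\,\gamma_1(x;x')\,\zeta(x')\,dx\,dx'.
\]
Then $|F(p;p')|\leq C|\hat w(p)|\,|\hat w(p')|$. By \eqref{eq:along}, $\|\langle p-p'\rangle^lF\|_{\rL^2}\leq C_{l,\delta}$ for all $l$.

Let $\varepsilon=(1-\alpha)/4$, and consider the shell $K\leq|(p;p')|\leq2K$ for large $K$. Where $|p-p'|\leq K^\varepsilon$, both $|p|$ and $|p'|$ exceed $K/4$. By \eqref{eq:tail}, the integral of $|F|$ over this part of the shell is at most $C_\delta K^{3\varepsilon-5}$. Over the rest, it is at most $C_{l,\delta}K^{3-\varepsilon l}$. Thus $\int\langle(p;p')\rangle^{4+\alpha}|F|\leq C_{\alpha,\delta}$, and Fourier inversion gives part 3.

For part 4, write $1_\Lambda\Gamma1_\Lambda=AA^*$, where $A$ is the Hilbert--Schmidt operator with kernel $\sqrt N\,1_\Lambda(x)\psi(x;y)$. Let $\lambda_j$ be the eigenvalues. On each of the $M$ cubes, we replace $u$ by the part with $|p|<K$ of the Fourier series of $\zeta u$, where $\zeta=1$ on the cube. This defines an operator of rank at most $C_0MK^3$. Its squared Hilbert--Schmidt distance to $A$ is at most $CMK^{-5}$. Hence
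\[
\sum_{j>C_0MK^3}\lambda_j\ \leq\ CMK^{-5}.
\]
For $j\geq2C_0M$, we choose $K^3=j/(2C_0M)$ and obtain $\lambda_j\leq CK^{-8}$. For smaller $j$, we use $j\lambda_j\leq\int_\Lambda\rho_1\leq CM$. \cqfd

\section{Screening and the thermodynamic limit.}\label{s:screen}

Let $n(z)=\sum_j\eta(z-x_j)$, so that
\begin{equation}\label{eq:poisson}
\Delta\Phi\ =\ 4\pi\,(n-\nu*\eta).
\end{equation}
For a given molecule, $\Phi$ and its derivatives are bounded uniformly in $z$ and in the configuration. We first show that electrons are rarely found where $\Phi$ is much lower than at some other point.

\begin{lemma}\label{lm:rare}
For all $y,z\in\R^3$ and all integers $p\geq2$,
\[
\E\Bigl(n(z)\,\bigl(\Phi(y)-\Phi(z)\bigr)_+^{p+1}\Bigr)\ \leq\ C_p\int_{B(z;2)}\rho_1 .
\]
\end{lemma}

\Pf Let $D$ be $\Phi(y)-\Phi(z)$ with the term $j=1$ omitted in \eqref{eq:Phi}. This changes it by at most $C$. Let
\[
m=\sum_{j\geq2}\bigl(\langle x_j-y\rangle^{-4}+\langle x_j-z\rangle^{-4}\bigr).
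\]
Then $|\nabla D|^2\leq Cm$. As $\langle\cdot\rangle^{-4}$ is integrable, \eqref{eq:B-dens} gives $m\leq C\sB(x)$ for all $x$. By \eqref{eq:B},
\[
(\sB*\eta)(z)-(\sB*\eta)(y)\ =\ D+(U*\eta)(z)-(U*\eta)(y).
\]
We have $\sB\geq1$ and $0\leq U*\eta\leq C$. So Lemma~\ref{lm:harnack} gives $D\leq C\sB(x)$ whenever $|x-z|\leq2$.

Let $F$ be real, bounded, Lipschitz, symmetric in $x_2,\dots,x_N$, and zero for $|x_1-z|\geq2$. By \eqref{eq:ims}, \eqref{eq:u}, and $-\Delta-U\geq-C$,
\begin{equation}\label{eq:F}
\max\bigl(\E(F^2m);\,\E(F^2D)\bigr)\ \leq\ C\,\E\bigl(F^2+|\nabla F|^2\bigr).
\end{equation}
Let $\zeta=(2-|x_1-z|)_+$. The choice $F=\zeta$ gives $\E(\zeta^2m)\leq C\,\E1_{\{\zeta>0\}}$. For $F=\zeta^{p+1}D_+^{p/2}$ and $\varepsilon>0$,
\begin{align*}
F^2+|\nabla F|^2\ &\leq\ C_p\bigl(\zeta^{2p}D_+^p+\zeta^{2p+2}D_+^{p-2}m\bigr)\\
&\leq\ \varepsilon F^2(D+m)+C_{p,\varepsilon}\bigl(1_{\{\zeta>0\}}+\zeta^2m\bigr).
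\end{align*}
With $\varepsilon$ small, \eqref{eq:F} yields $\E(\zeta^{2p+2}D_+^{p+1})\leq C_p\,\E1_{\{\zeta>0\}}$. We multiply by $N$ and note that $\zeta\geq1$ where $\eta(z-x_1)\neq0$. \cqfd

\Pfof{Theorem~\ref{th:screen}, parts 1 and 2} Let $\tilde\eta$ be the uniform probability density on $B(0;2)$, and set
\[
\tilde\Phi=W*(\nu*\eta-\rho_1*\tilde\eta),\qquad\Omega=\sup\tilde\Phi-\inf\tilde\Phi<\infty .
\]
The function $W*(\eta-\tilde\eta)$ is bounded with compact support, and $\rho_1\leq C$. Hence $|\tilde\Phi-\E\Phi|\leq C$.

Fix an integer $l\geq5$. For $s\geq1$, let $G_s(t)=(t-s)_+^3$ and
\[
M_s\ =\ \sup_{y,z}\,\E\,G_s\bigl(\Phi(y)-\Phi(z)\bigr).
\]
Fix $y$ and write $D(z)=\Phi(y)-\Phi(z)$. Since $G_s'(t)\leq3s^{-l}t_+^{l+2}$, Lemma~\ref{lm:rare} gives
\[
\E\bigl(n(z)\,G_s'(D(z))\bigr)\ \leq\ \varepsilon_s\,(\rho_1*\tilde\eta)(z),\qquad\varepsilon_s:=C_l\,s^{-l}.
\]
Consider $\omega(z)=\E\,G_s(D(z))+\varepsilon_s\tilde\Phi(z)$. The second term is chosen to cancel the electronic density in $\Delta\omega$. Indeed, by \eqref{eq:poisson} and the convexity of $G_s$,
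\begin{equation}\label{eq:subh}
\Delta\omega\ \geq\ 4\pi\,(\nu*\eta)\,\bigl(\E\,G_s'(D)-\varepsilon_s\bigr).
\end{equation}
Set $\Phi(\infty)=\tilde\Phi(\infty)=0$. Then $\omega$ and $\E\,G_s'(D)$ are continuous on the compact space $\R^3\cup\{\infty\}$. Let $S$ be the closed subset where $\E\,G_s'(D)\leq2\varepsilon_s$. We claim that $\omega$ attains its maximum at a point of $S$.

Suppose not. On $\R^3\setminus S$, we have $\Delta\omega\geq4\pi\varepsilon_s\,\nu*\eta\geq0$. By the strong maximum principle, the set of maximum points in $\R^3$ is open and closed. If it is not empty, then $\omega$ is constant and $S$ is empty, which contradicts $\nu\neq0$. So $\infty\notin S$ is the only maximum point. Then $\omega$ is subharmonic outside a ball, and the maximum principle gives
\begin{equation}\label{eq:hopf}
\omega(z)\ \leq\ \omega(\infty)-c/|z|
\end{equation}
for some $c>0$ and all large $z$. On the other hand, by convexity,
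\[
\omega(z)-\omega(\infty)\ \geq\ -\E\bigl(G_s'(D(\infty))\,\Phi(z)\bigr)+\varepsilon_s\tilde\Phi(z).
\]
Average the right side over the sphere $|z|=R$ and multiply by $R$. By Newton's theorem and dominated convergence, the limit as $R\to\infty$ is
\[
(N-Z)\,\bigl(\E\,G_s'(D(\infty))-\varepsilon_s\bigr)\ \geq\ 0 .
\]
This contradicts \eqref{eq:hopf} and proves the claim. It is here that $N\geq Z$ is used.

Distinguishing $t\leq3s$ and $t\geq3s$, we see that $G_s\leq sG_s'+8G_{2s}$. We compare $\omega(z)$ with its maximum on $S$ and take the supremum over $y$ and $z$. This gives
\[
M_s\ \leq\ \varepsilon_s\,(2s+\Omega)+8M_{2s}.
\]
For the given molecule, $M_s=0$ when $s$ is large. Since $l\geq5$, iteration yields $M_s\leq C_l\,s^{1-l}(1+\Omega)$. By Jensen's inequality,
\[
\Omega\ \leq\ C+M_1^{1/3}\ \leq\ C+C(1+\Omega)^{1/3}.
\]
So $\Omega\leq C$, and $M_s\leq C_l\,s^{1-l}$ for every $l\geq5$. Sending $y$ or $z$ to infinity, we get $\E(|\Phi(z)|-s)_+^3\leq C_l\,s^{1-l}$. This proves part 1.

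By \eqref{eq:poisson},
\begin{equation}\label{eq:green}
\sum_j(f*\eta)(x_j)-\int f*\eta\,d\nu\ =\ \frac1{4\pi}\int(\Delta f)\,\Phi .
\end{equation}
Minkowski's inequality gives \eqref{eq:stat}. For the ball $B(z;R)$, take $0\leq f\leq1$ equal to $1$ on $B(z;R+1)$, supported in $B(z;R+2)$, with $|\Delta f|\leq C$. Then $\|\Delta f\|_{\rL^1}\leq CR^2$. The masses of $\nu$ and $\rho_1$ in $B(z;R+3)\setminus B(z;R)$ are also at most $CR^2$. This proves part 2. \cqfd

\Pfof{Theorem~\ref{th:screen}, part 3} In $E_N=H_N[\psi]$, drop the kinetic energy of one electron and bound the energy of the others from below by $E_{N-1}$. Summing over the chosen electron, and using $W\geq W*\eta*\eta$, we get
\begin{align*}
N(E_{N-1}-E_N)\ &\leq\ \E\Bigl(\sum_iV(x_i)-\sum_{i\neq j}W(x_i-x_j)\Bigr)\\
&\leq\ \int(V-V*\eta*\eta)\,\rho_1+\E\int n\,\Phi+CN .
\end{align*}
The first integral is at most $CZ$. Since $W$ is positive definite, $\int n\,\Phi\leq\int(\nu*\eta)\,\Phi$, whose expectation is at most $CZ$ by part 1. As $Z\leq N$, we obtain $E_{N-1}-E_N\leq C$.

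Now let $\supp\nu\subset B(0;R)$. We may assume that $R\geq10$. By \eqref{eq:stat} with cut-off functions on scale $R$,
\begin{equation}\label{eq:inner}
\int_{|x|\leq3R}\rho_1\leq Z+CR,\qquad\int_{2R\leq|x|\leq3R}\rho_1\leq CR .
\end{equation}
For the outer electrons, we localise Lieb's argument \cite{li}. Let $\vartheta(x)=\min(1;(|x|/R-2)_+)$, $N_o=\sum_i\vartheta(x_i)^2$, and $F(x)=\vartheta(x)|x|^{1/2}(1+\varepsilon|x|)^{-1/2}$. Then
\[
|\nabla F|^2\ \leq\ \frac{F^2}{4|x|^2}+\frac CR\,1_{\{2R\leq|x|\leq3R\}}.
\]
We apply \eqref{eq:ims} to $F(x_i)$ and use $H_{N-1}\geq E_N$, Hardy's inequality, and \eqref{eq:inner}. Summing over $i$ and letting $\varepsilon\to0$, we get
\begin{equation}\label{eq:lieb}
\E\sum_i\vartheta(x_i)^2|x_i|\Bigl(\sum_{j\neq i}W(x_i-x_j)-V(x_i)\Bigr)\ \leq\ C .
\end{equation}
Let $0\leq\zeta\leq1$ be a cut-off function on scale $R$, equal to $1$ on $B(0;6R/5)$ and supported in $B(0;3R/2)$. For $|x|\geq2R$, let $f_x=\zeta\,W(x-\cdot)$. Then $f_x*\eta$ is at most $W(x-\cdot)$, equals it on $\supp\nu$, and vanishes on $\supp\vartheta$. Moreover $|\Delta f_x|\leq CR^{-2}|x|^{-1}$. By \eqref{eq:green}, for $|x_i|\geq2R$ the bracket in \eqref{eq:lieb} is at least
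\[
\sum_{j\neq i}\vartheta(x_j)^2\,W(x_i-x_j)-\frac X{|x_i|},\qquad X:=CR^{-2}\int_{B(0;2R)}|\Phi| .
\]
By part 1, $\E X^2\leq CR^2$. Since $|x_i|+|x_j|\geq|x_i-x_j|$, \eqref{eq:lieb} gives
\[
\tfrac12\,\E(N_o^2-N_o)\ \leq\ \E(N_oX)+C .
\]
Hence $\E N_o\leq CR$. With \eqref{eq:inner}, this yields $N\leq Z+CR$. \cqfd

\Pfof{Corollary~\ref{cor:limit}} By part 1 of Theorem~\ref{th:reg}, the Arzel\`a--Ascoli theorem and a diagonal argument, all the $\gamma_k$ converge locally uniformly along a subsequence. The bounds of Theorem~\ref{th:reg} and the neutrality estimate pass to the limit.

The expectation in $\psi_n$ of a normally ordered monomial in creation and annihilation operators is either zero or a matrix element of some $\gamma_k$. Monomials with continuous, compactly supported arguments span a dense subspace of the algebra. So the states converge weakly to a state with the limiting density matrices.

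Let $B$ be a ball. The restriction of $\psi_n$ to $B$ is a density operator on the Fock space over $\rL^2(B;\C^q)$. By \eqref{eq:coercive-ball}, these density operators give bounded expectations to the second quantisation of $1-\Delta$ with Neumann condition on $B$. That operator has compact resolvent. The restrictions are therefore relatively compact in trace norm, and the limit state is locally normal. \cqfd

\section*{Appendix.}

\Pfof{Lemma~\ref{lm:U}} By \eqref{eq:sum}, \eqref{eq:hyp}, and the Cauchy--Schwarz inequality,
\[
U(x)^2\ \leq\ C+C\int_{B(x;1)}|x-y|^{-2}\,d\nu(y).
\]
Multiply by $|f(x)|^2$, integrate, and use \eqref{eq:hardy} and again \eqref{eq:hyp}. This gives $\|Uf\|\leq C\|f\|_{\rW^{1,2}}$. The form bound follows from $U\leq\varepsilon U^2+1/\varepsilon$. The local $\rL^2$ bound follows by taking a cut-off function for $f$.

For $j\leq2$, we have $|\nabla^jY(x)|\leq Ce^{-|x|}(1+|x|^{-1-j})$. The bound on $\rd_hY$ follows, since $|x|^{-2}$ is locally in $\rL^{6/5}$. On $\{|x|\leq2|h|\}$, each of the three terms of $\rD_hY$ has $\rL^{6/5}$ norm at most $C|h|^{3/2}$. On $\{|x|>2|h|\}$, we have $|\rD_hY(x)|\leq C|h|^2e^{-|x|}(1+|x|^{-3})$, and the $\rL^{6/5}$ norm of $|x|^{-3}$ on this set is $C|h|^{-1/2}$. This proves the bound on $\rD_hY$. Minkowski's inequality and \eqref{eq:sum} give the bounds for $U$. \cqfd

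\Pfof{Lemma~\ref{lm:count}} Divide $\R^3$ into unit cubes. On each cube $Q$, the values of $g$ are comparable to $\int_Qg$, and $Y(x-x')\geq c>0$ for $x,x'\in Q$, with universal constants. The number $n_Q$ of points in $Q$ satisfies $n_Q\leq\varepsilon'n_Q(n_Q-1)+1+1/\varepsilon'$ for every $\varepsilon'>0$. We multiply by $\int_Qg$ and sum over $Q$. \cqfd

\end{document}
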